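\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}} \def\R{\mathbb{R}} \def\Z{\mathbb{Z}} \def\disk{\mathbb{D}}
\def\Hc{\mathcal{H}} \def\Mc{\mathcal{M}} \def\Oc{\mathcal{O}}
\def\Pc{\mathcal{P}} \def\Kc{\mathcal{K}} \def\Zc{\mathcal{Z}}
\def\Poly{\mathrm{Poly}} \def\Re{\operatorname{Re}} \def\Im{\operatorname{Im}}
\def\ol{\overline} \def\la{\lambda} \def\ta{\theta} \def\om{\omega}
\def\eps{\varepsilon} \def\le{\leqslant} \def\ge{\geqslant}

\begin{document}

\title[The closed cubic principal hyperbolic component]
{The closure of the cubic principal hyperbolic component is not simply connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

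\begin{abstract}
The principal hyperbolic component of cubic polynomials is a cell. Its closure meets every
bounded type Siegel slice (a Zakeri slice) in a set modeled on a quadratic Julia set.
We show that these slices do not fit together into a tame space: the closure is not simply
connected. Near every boundary point of the central part of a Zakeri slice, it contains
continuum many loops that are linearly independent in the first singular homology group
of the whole cubic connectedness locus. Each of these loops visits infinitely many parabolic slices.
\end{abstract}

\maketitle

\section{Introduction}

Standard notions of polynomial dynamics are used freely; they can be found in \cite{Mi1}.

Let $\Poly_3\cong\C^2$ be the space of affine conjugacy classes $[P]$ of cubic polynomials,
and let $\Mc_3\subset\Poly_3$ be the connectedness locus.
The \emph{principal hyperbolic component} $\Hc_3$ is the hyperbolic component of $[z^3]$.
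Its quadratic counterpart is bounded by the main cardioid and has a closed disk as its closure.
Classical results suggest that, up to homotopy, the cubic picture is just as simple.
The component $\Hc_3$ is an open cell \cite{Mi2}, and the connectedness locus of monic centered
cubic polynomials is a nested intersection of closed balls \cite{BH}.

The compactum $\ol{\Hc_3}$ has mostly been studied one slice at a time.
Let $\C_\la$ be the space of classes of cubic polynomials with a marked fixed point of
multiplier $\la$. Its \emph{central part} $\Pc_\la$ consists of the classes that lie in $\ol{\Hc_3}$.
Petersen and Tan Lei \cite{PT} gave dynamical coordinates on $\Hc_3$ and on parts of its
boundary with $|\la|<1$.
If $\la=e^{2\pi i\ta}$ with $\ta$ of bounded type, then $\C_\la$ is called a \emph{Zakeri slice},
after \cite{Za1}. For such $\la$, Blokh, Oversteegen, Shepelevtseva and Timorin \cite{BOST} mapped $\Pc_\la$
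continuously to a model built from the filled Julia set of $Q_\la(z)=\la z(1-z/2)$.
Yang and Zhang \cite{YZ} then proved that $\Pc_\la$ is homeomorphic to such a model.
Thus $\Pc_\la$ is a locally connected tree of disks.

The question behind this work is what $\ol{\Hc_3}$ looks like as a whole.
We prove that it is wild, and that the wildness is already present along the Zakeri slices.
Below, $H_1$ denotes singular homology with integer coefficients.

\begin{Mthm}
The closure of the principal hyperbolic component of cubic polynomials is not simply connected.
More precisely, let $\la=e^{2\pi i\ta}$ with $\ta$ of bounded type, let $[P]$ be a boundary point of $\Pc_\la$
in $\C_\la$, and let $W$ be any neighborhood of $[P]$ in $\Poly_3$. Then the image of
$$
H_1(\ol{\Hc_3}\cap W)\longrightarrow H_1(\Mc_3)
$$
contains a free abelian group of rank continuum.
\end{Mthm}

A compactum with the homotopy type of a CW complex has finitely generated $H_1$.
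This gives the following corollary, which also applies to the Main Cubioid of \cite{BOPT}.

\begin{cor}
No compactum lying between $\ol{\Hc_3}$ and $\Mc_3$ is semilocally simply connected or
has the homotopy type of a CW complex. In particular, $\ol{\Hc_3}$ is not contractible, is not an
absolute neighborhood retract, and is not a manifold with boundary.
\end{cor}

Here is the idea of the proof. The interior of $\Pc_\la$ is made of disks, called capture components.
Let $p_n/q_n$ be the convergents of $\ta$. Near a given point of such a disk there are parabolic polynomials
with multiplier $e^{2\pi ip_n/q_n}$ that can be reached from $\Hc_3$ in two ways.
One way is radial. The other is along a horocycle, on which an external ray winds many times around
a point of the free critical orbit. Together, the two approaches form a tiny loop.
Any surface spanning this loop must reach deep into the capture component.
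Where two capture components touch, we get tiny loops of two kinds, whose spanning surfaces
go in opposite directions. An alternating infinite product of such loops cannot be spanned.
This last step is the mechanism of Griffiths' example \cite{Gr} of two contractible spaces whose
one-point union is not simply connected.

The closest earlier results are the following.
Lavaurs \cite{La} used parabolic implosion to show that $\Mc_3$ is not locally connected; see also
\cite{EY}. Y.~Wang \cite{Wa} obtained a similar result for the bundle of filled Julia sets over the
Mandelbrot set. Limits of spiraling external rays are described in \cite{PZ}.
Luo \cite{Luo} proved that in degrees $d\ge4$ the principal hyperbolic component bumps into itself, so that its
closure is not a manifold with boundary; that theorem does not cover degree three.
Large locally connected parts of the boundaries of hyperbolic components are found in \cite{GWW}.
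Our control of parabolic maps close to a Siegel map follows the approach of Ch\'eritat \cite{Ch1,Ch2}
and Buff--Ch\'eritat \cite{BC2}.
We do not construct a model of $\ol{\Hc_3}$; the Main Theorem exhibits a feature that every model must have.

\section{Background and the key step of the Main Theorem}
\label{s:bg}

Throughout, $\ta\in(0,1)$ is an irrational number of bounded type with convergents $p_n/q_n$.
We set $\la=e^{2\pi i\ta}$ and $\om_n=e^{2\pi ip_n/q_n}$, and we write $\disk(R)=\{|x|<R\}$, $\disk=\disk(1)$.
We work with the family
$$
P_{\mu,c}(z)=\mu z\left(1-\frac12\left(1+\frac1c\right)z+\frac{z^2}{3c}\right),
$$
whose critical points are $1$ and $c$, and we put $P_{\mu,\infty}=Q_\mu$.
The polynomials $P_{\mu,c}$ and $P_{\mu,c'}$ are linearly conjugate if and only if $c'\in\{c,1/c\}$.

Let $\Delta_c$ be the Siegel disk of $P_{\la,c}$ around $0$.
Since $P_{\mu,c}=(\mu/\la)P_{\la,c}$, every $P_{\mu,c}$ with $\mu\neq0$ is injective on $\Delta_c$.
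In particular, $c\notin\Delta_c$.
The parameters $c$ with $1,c\in\partial\Delta_c$ form the \emph{Zakeri curve} $\Zc$ \cite{Za1}.
This Jordan curve separates $0$ from $\infty$, and $c\mapsto1/c$ exchanges its two sides.
Let $\Oc$ be the side containing $\infty$, with $\infty$ included.
A \emph{capture component} is a component of the set of $c\in\Oc\setminus\{\infty\}$ such that the
$P_{\la,c}$-orbit of $c$ enters $\Delta_c$. We call it \emph{central} if it lies in $\Pc_\la$.
We use four known results.

\begin{thm}[\cite{Za1,Za2,WY}]
\label{t:zak}
For $c\in\Oc$, the disk $\Delta_c$ is a Jordan domain with $1\in\partial\Delta_c$.
The Riemann map $\psi_c:\disk\to\Delta_c$ with $\psi_c(0)=0$ and $\psi_c(1)=1$ depends holomorphically on $c\in\Oc$.
Every capture component $B$ is a Jordan domain, and there is $m\ge1$ such that
$\zeta(c)=\psi_c^{-1}(P_{\la,c}^m(c))$ is a conformal isomorphism from $B$ onto $\disk$.
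\end{thm}

The point $c=\infty$ is no exception here, since the orbit of $1$, and hence $\partial\Delta_c$, moves
holomorphically over all of $\Oc$.

\begin{thm}[\cite{YZ}]
\label{t:yz}
The set of $c\in\Oc\cup\Zc$ representing points of $\Pc_\la$ is homeomorphic to the filled Julia set
of $Q_\la$ minus the Siegel disk. The central capture components correspond to the other bounded
Fatou components of $Q_\la$.
\end{thm}

Consequently, the points at which two distinct central capture components touch are dense in $\partial\Pc_\la$.

\begin{thm}[\cite{BCOT}]
\label{t:bcot}
If $c$ lies in a capture component, then $P_{\la,c}$ is on the boundary of exactly one bounded hyperbolic component.
\end{thm}

\begin{thm}[\cite{Ch1,BC1}]
\label{t:size}
Write $Q_{\om_n}^{q_n}(z)=z+C_nz^{q_n+1}+\cdots$. Then $|C_n|^{-1/q_n}$ converges to the conformal radius
$|\psi_\infty'(0)|$ of the Siegel disk of $Q_\la$.
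\end{thm}

For a capture component $B$, let $V_B$ be the set of pairs $(\mu,c)$ with $\mu\ne0$ and $c\in B$ such that the two other
fixed points of $P_{\mu,c}$ have multipliers of modulus greater than $|\mu|$.

\begin{lem}
\label{l:chart}
The set $V_B$ is open and contains $\{\la\}\times B$.
The map $(\mu,c)\mapsto[P_{\mu,c}]$ embeds it as an open subset of $\Poly_3$,
and the images for different $B$ are disjoint.
\end{lem}

\begin{proof}
For $c\in B$, neither critical point of $P_{\la,c}$ can be attracted to an attracting cycle.
A second fixed point cannot be neutral for all $c$, since $c$ escapes when it is large.
So it cannot be neutral for any $c\in B$: a small change of $c$ would make it attracting.
Hence the other fixed points are repelling, and $\{\la\}\times B\subset V_B$.
An affine conjugacy between maps from $V_B$ and $V_{B'}$ preserves the fixed point with the smallest multiplier,
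so it is linear. As $c$ and $1/c$ cannot both lie in $\Oc$, the two parameters coincide.
The image is open by invariance of domain.
\end{proof}

From now on $V_B$ is regarded as a subset of $\Poly_3$ with coordinates $\mu$ and $\zeta$.
Most of the paper is devoted to the following statement.

\begin{thm}
\label{t:handle}
Let $B$ be a central capture component, and let $c_0\in B$ satisfy $|\zeta(c_0)|>9/10$.
Let $W\subset V_B$ be a neighborhood of $(\la,c_0)$ on which $|\zeta|>1/2$.
For every large $n$ there is a loop $\ell$ in $W\cap\ol{\Hc_3}$, based at $(\la,c_0)$, with the following properties.
\begin{enumerate}
\item Along $\ell$, the multiplier $\mu$ stays in $\disk\cup\{\la,\om_n\}$.
\item For every small $\delta>0$ there are a compact set $\Pi\subset V_B$, on which $|\mu-\om_n|\le\delta$, and a function
$\Theta:\Mc_3\to\R/\Z$ such that $\Theta$ vanishes outside $\Pi$,
is continuous except at points of $\Pi$ with $|\zeta|=1/2$, and has degree one along $\ell$.
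\end{enumerate}
\end{thm}

\subsection*{Plan of the paper}
Section \ref{s:res} introduces a coordinate on most of $\Delta_c$ in which $P_{\mu,c}$ is almost affine when $\mu$ is very close to $\om_n$.
The loop $\ell$ is constructed in Section \ref{s:loop}.
Section \ref{s:rays} uses external rays to define $\Theta$ and completes the proof of Theorem \ref{t:handle}.
In Section \ref{s:main} we deduce the Main Theorem by a topological argument.

\section{Resonant coordinates}
\label{s:res}

We abbreviate $p=p_n$, $q=q_n$, $\om=\om_n$ and $P=P_{\mu,c}$. All limits are taken as $n\to\infty$, and all statements concern large $n$.
The constants $C$, and those implied by $O(\cdot)$, do not depend on $n$.

\subsection{A normal form}
Let $\Lambda_n$ be the set of $\mu=e^{2\pi it-y}$ such that $|y|\le q^{-2}$ and $t$ is within $q^{-3}$ of
the segment between $\ta$ and $p/q$. Set $g=\psi_c^{-1}\circ P\circ\psi_c$.
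On compact subsets of $\disk$, locally uniformly in $c\in\Oc$, we have
\begin{equation}
\label{e:g}
g(x)=\mu x+O(q^{-2}x^2),\qquad \mu\in\Lambda_n .
\end{equation}

\begin{lem}
\label{l:nf}
Let $R<1$, and let $c$ range over a compact subset of $\Oc$.
There are polynomials $h_1$ and $h$ of the form $x+O(x^2)$, holomorphic in $(\mu,c)$, independent of $R$,
and converging to the identity uniformly on $\disk(R)$, with the following properties for $|x|\le R$.
\begin{enumerate}
\item If $\mu\in\Lambda_n$, then $g_1=h_1^{-1}\circ g\circ h_1$ satisfies
$|g_1(x)/(\mu x)-1|\le(|x|/R)^q$.
\item If $|\mu-\om|\le q^{-3}$, then
$$
h^{-1}\circ g\circ h(x)=\mu x\bigl(1+Ax^q+A'x^{2q}+x^{3q}A''(x)\bigr),
$$
where $|A|$, $|A'|$ and $|A''(x)|$ are at most $e^{o(q)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $0<k<q$, both $k\ta$ and $kp/q$ are at distance at least $1/(2q)$ from $\Z$, and no integer lies between them.
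Hence $|\mu^k-1|\ge1/(Cq)$ on $\Lambda_n$.
Write $g(x)=\mu x+G(x)$ and $h_1(x)=x+\eta(x)$, with $\eta=\sum_{k=2}^q\eta_kx^k$. We solve
$$
\eta(\mu x)-\mu\eta(x)\equiv G(x+\eta(x))\pmod{x^{q+1}} .
$$
Take $R<R_1<R_2<1$ and use the submultiplicative norm $\sum|\eta_k|R_1^k$.
The operator on the left has an inverse of norm $O(q)$.
By \eqref{e:g}, the coefficients of $G$ are $O(q^{-2}R_2^{-k})$.
So on the ball of radius $(R_2-R_1)/2$ the right side has norm and Lipschitz constant $O(q^{-2})$.
By the contraction principle, the unique formal solution has norm $O(1/q)$.
Thus $g_1(x)/(\mu x)-1$ vanishes to order $q$ at $0$ and is $O(1/q)$ on $|x|=R$.
The Schwarz lemma gives (1).

(2) Now $|\mu^k-1|\ge1/(Cq)$ for all $k<3q$ not divisible by $q$.
Suppose that a map has the form $\mu x+\sum_{k>q}a_kx^k$, and let $l\in\{1,2\}$. Conjugation by
$$
x+\sum_{k=lq+2}^{lq+q}\frac{a_k}{\mu^k-\mu}\,x^k
$$
removes the terms of degrees $lq+2,\dots,lq+q$ and does not change the lower ones.
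If the map is bounded on a disk, then on any smaller disk this change of variable is exponentially close to the identity.
Apply this to $g_1$, first with $l=1$ and then with $l=2$.
The resulting map has the required form and is bounded on $\disk(R')$ for every fixed $R'<1$.
Cauchy's estimates bound $A$, $A'$ and $A''$ by $C(R')^{-3q}$. Since $R'$ can be arbitrarily close to $1$, the bounds are $e^{o(q)}$.
\end{proof}

\subsection{The parabolic slices}
Fix a capture component $B$, with $m$ and $\zeta$ as in Theorem \ref{t:zak}, and a compact set $\Kc\subset B$.

\begin{lem}
\label{l:alone}
Let $c\in\Kc$ and $P=P_{\om,c}$. Then every cycle of parabolic Fatou components of $P$ of period at most $q$ contains the critical point $1$.
\end{lem}

\begin{proof}
Otherwise $c$ is the only critical point in such a cycle, of period $k\le q$, say.
Then $c$ is on the boundary of the maximal attracting petal \cite[\S10]{Mi1}.
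So there is a univalent map $\Psi$ from $\{\Re w>0\}$ to the Fatou component of $c$, continuous at $0$, with
$\Psi(0)=c$ and $\Psi(w+1)=P^k(\Psi(w))$.
Put $l=\lceil m/k\rceil$ and $\gamma_i=P^i(\Psi([0,l]))$. The curve $\gamma_0$ joins $c$ to $P^{kl}(c)$, and $m\le kl\le q+m$.

The maps $P^{i'}\circ\Psi$ with $0\le i'<k$ are univalent and have disjoint images in the filled Julia set.
If $i=ak+i'$ with $a\ge1$, then $\gamma_i=P^{i'}\circ\Psi([a,a+l])$.
By Koebe's theorem, $(\operatorname{diam}\gamma_i)^2$ is at most $C$ times the area of the image of the
$1/2$-neighborhood of $[a,a+l]$. Since $l\le m$, these images have bounded overlap.
Thus $\sum_{i=q}^{2q}(\operatorname{diam}\gamma_i)^2\le C$, and
$\operatorname{diam}\gamma_i\to0$ for some $i\in[q,2q]$.

By \eqref{e:g}, the first $2q$ iterates of $g$ are $O(1/q)$-close to rotations on compact subsets of $\disk$.
This has two consequences.
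First, $P^{kl}(c)$ lies in $\psi_c(\disk(R))$ for a fixed $R<1$, so its distance from $c$ is bounded below.
Second, the branch of $P^{-(i-m)}$ taking $P^i(c)$ to $P^m(c)$ is defined, with bounded derivative, on a disk of fixed radius.
Hence $\operatorname{diam}\gamma_m\to0$. As $m$ is fixed and $\gamma_0$ is connected, $\operatorname{diam}\gamma_0\to0$.
This is a contradiction.
\end{proof}

\begin{cor}
\label{c:simple}
\begin{enumerate}
\item There is $\delta_n>0$ such that all fixed points of $P_{\mu,c}^q$ are simple whenever
$c\in\Kc$ and $0<|\mu-\om|\le\delta_n$.
\item The coefficient $A=A(\mu,c)$ satisfies $|A(\om,c)|^{1/q}\to1$ uniformly on $\Kc$.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{l:alone}, the map $P_{\om,c}$ has only one cycle of parabolic components of period at most $q$.
So $0$ has exactly $q$ petals, that is, $A(\om,c)\ne0$, and $P_{\om,c}^q$ has no other multiple fixed point.
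When $\mu\neq\om$ is close to $\om$, the point $0$ splits into a simple fixed point of $P^q$ and $q$ further ones.
These form a cycle of exact period $q$, so they are simple too. This proves (1).

The number $qA(\om,c)/\psi_c'(0)^q$ is the coefficient of $z^{q+1}$ in $P_{\om,c}^q$.
So the functions $f_n(c)=q^{-1}\log|A(\om,c)|$ are subharmonic on $\Oc$.
Lemma \ref{l:nf} gives $\limsup f_n\le0$ locally uniformly, and Theorem \ref{t:size} gives $f_n(\infty)\to0$.
Therefore $(f_n)$ is precompact in $L^1_{\rm loc}$, and every limit is a nonpositive subharmonic function vanishing at $\infty$.
Hence $f_n\to0$ in $L^1_{\rm loc}(\Oc)$; compare \cite{Ch2}.
On every relatively compact subdomain of $B$ the functions $f_n$ are eventually harmonic, so the convergence is uniform on $\Kc$.
\end{proof}

\subsection{An almost affine coordinate}
Fix $\rho\in(9/10,1)$ and set
$$
M=\rho^{-q},\qquad \mu=\om e^{-s/q},\qquad\text{so that }\mu^q=e^{-s}.
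$$
Note that $M$ eventually exceeds every quantity of size $e^{o(q)}$. Let $|s|\le1/M$ and $|\zeta|\le\rho$.
By Cauchy's estimate in $\mu$ and Corollary \ref{c:simple}, we have $A(\mu,c)/A(\om,c)\to1$.
So there is a holomorphic branch $\nu=(-qA)^{1/q}$ that tends to $1$ uniformly. The map
$$
\chi(x)=\psi_c(h(x/\nu))
$$
is univalent on $\disk(\sqrt\rho)$, takes values in $\Delta_c$, and is uniformly close to $\psi_c$.
We use $x$ as a coordinate in the dynamical plane and put $u=x^{-q}$.
A prime will denote the coordinate of the $P$-image of a point.
In the new coordinate, the coefficient $A$ becomes $-1/q$. So for $|u|\ge M$, that is, for $|x|\le\rho$, Lemma \ref{l:nf} gives
\begin{equation}
\label{e:u}
x'=\mu x\Bigl(1+O\Bigl(\frac1{qu}\Bigr)\Bigr),\qquad
u'=e^s\Bigl(u+1+\frac bu+\eps\Bigr).
\end{equation}
Here $b$ depends only on the parameters, $|b|\le M$, and $|\eps|\le M/|u|^2$.
For $s\ne0$, put $\tau=1-e^{-s}$ and $v=1+\tau u$. Then
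\begin{equation}
\label{e:v}
v'=e^s\Bigl(v+\tau\Bigl(\frac bu+\eps\Bigr)\Bigr).
\end{equation}
Thus orbits nearly follow logarithmic spirals in the $v$-plane. The fixed point $0$ is at $v=\infty$.
The formula holds outside a tiny disk around $v=1$, which hides the rest of the dynamical plane.

Let $x_0$ be the $x$-coordinate of the point $z=P^m(c)$, and put $X=x_0^{-q}$.
For fixed $s$, the number $x_0$ is a holomorphic function of $\zeta$ that is uniformly close to $\zeta$.
Hence $(s,x_0)$ can serve as coordinates in the parameter space for $|x_0|\le\rho^2$.

\section{Loops}
\label{s:loop}

From now on, $B$ is central. Let $0<|\mu|<1$, and let $\kappa$ be the Koenigs function on the basin of $0$.
Recall from \cite[Lemma 8.5]{Mi1} that the local inverse $\Psi$ of $\kappa$ extends to a maximal round disk
and homeomorphically to its closure. The image of the boundary circle lies in the basin and contains a critical point.
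We call such a critical point \emph{principal}.
If $c$ is attracted to $0$ and is not principal, then both critical points are attracted to $0$.
In that case $P$ is hyperbolic and lies in $\Mc_3$.

\subsection{Two criteria of hyperbolicity}
Let $T_n$ be the set of parameters with $|\zeta|\le\rho^7$ and $\mu=e^{2\pi it-y}$, where $t$ lies between $\ta$ and $p/q$, and $M^{-4}\le y\le q^{-2}$.

\begin{lem}
\label{l:trap}
The set $T_n$ lies in $\Hc_3$. The union $\bigcup_{k\ge n}T_k$ contains all $(e^{-y}\la,c)$ with $0<y\le q^{-2}$ and $|\zeta(c)|\le\rho^7$.
\end{lem}

\begin{proof}
Apply Lemma \ref{l:nf}(1) with $R=\rho$. For $|x|\le\rho^6$ we get $|g_1(x)/(\mu x)-1|\le M^{-5}$, and so $|g_1(x)|\le e^{-y/2}|x|$.
In the coordinate used for $g_1$, the Koenigs function on this disk is
$$
\lim_{k\to\infty}\mu^{-k}g_1^k(x)=x\exp\bigl(O(M^{-5}/y)\bigr)=x(1+o(1)).
$$
So $\Psi$ is defined on a disk of radius $\rho^6-o(1)$.
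The point $P^m(c)$ has coordinate of modulus at most $\rho^7+o(1)$. Hence $c$ is attracted to $0$ and $|\kappa(c)|\le\rho^7+o(1)$.
Thus $c$ is not principal, and $P$ is hyperbolic.

Since $q_{n+1}^{-2}>\rho^{4q_n}$, the sets $T_n$ and $T_{n+1}$ overlap along $t=\ta$.
This proves the second claim. It also shows that $\bigcup_{k\ge n}T_k$ lies in a single bounded hyperbolic component
whose boundary meets $\{\la\}\times B$. As $B$ is central, this component is $\Hc_3$ by Theorem \ref{t:bcot}.
\end{proof}

\begin{dfn}
Let $v_0=1+\tau X$. The parameter $(s,x_0)$ is \emph{admissible} if
$$
0<|s|\le M^{-3},\quad \Re s\ge M^3|s|^2,\quad M^4\le|X|\le3^q,\quad |v_0|\ge1/3,
$$
and
\begin{equation}
\label{e:adm}
|v_0e^{ts}-1|\ge M^4|s|(1+t|s|)\quad\text{for all $t\ge0$ with $|v_0e^{ts}|\le5$.}
\end{equation}
\end{dfn}

\begin{lem}
\label{l:adm}
For an admissible parameter, both critical points are attracted to $0$.
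\end{lem}

\begin{proof}
Note that $M|v_0|=o(|X|)$. Let $D$ be the neighborhood of $z$ that $u$ maps conformally onto the disk $|u-X|<M|v_0|$.

\smallskip
\emph{Step 1: orbits of points of $D$ stay in the region $|u|\ge M$ and converge to $0$.}
Let $u_k$ be the $u$-coordinates along such an orbit, and put $w_k=1+\tau u_k$.
We compare the orbit with the spiral
$$
\hat w(t)=w_0e^{ts},\qquad \hat u(t)=(\hat w(t)-1)/\tau .
$$
We have $w_0=v_0(1+O(M|s|))$. So $|\hat w(t)|\ge1/4$ for $t\ge0$, and \eqref{e:adm} gives
\begin{equation}
\label{e:far}
|\hat u(t)|\ge M^3(1+t|s|)\quad\text{as long as }|\hat w(t)|\le4 .
\end{equation}
Let $k_1\ge0$ be the first integer with $|\hat w(k_1)|\ge3$. We prove by induction that
\begin{equation}
\label{e:ind}
|u_k-\hat u(k)|\le|\hat u(k)|/100\qquad(0\le k\le k_1).
\end{equation}
This is trivial for $k=0$. Assume it for all $i<k$. For such $i$ we have $|u_i|\ge M^3/2$ and $1/5\le|w_i|\le5$.
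Using \eqref{e:v}, the identity $\frac1{uv}=\frac1u-\frac\tau v$, and \eqref{e:u}, we obtain
\begin{align*}
\log\frac{w_{i+1}}{e^sw_i}&=\frac{\tau b}{u_i}+O\bigl(M|s|(|u_i|^{-2}+|s|)\bigr),\\
\frac1{u_i}&=\log\frac{u_{i+1}}{u_i}+O\bigl(M|u_i|^{-2}+|s|\bigr).
\end{align*}
Summation gives
\begin{equation}
\label{e:sum}
\log\frac{w_k}{\hat w(k)}=\tau b\sum_{i<k}\log\frac{u_{i+1}}{u_i}
+O\Bigl(M^2|s|\sum_{i<k}\bigl(|u_i|^{-2}+|s|\bigr)\Bigr).
\end{equation}

Divide $[0,k]$ into at most $1+k|s|$ intervals of length at most $1/|s|$.
On each of them the velocity $\hat w(t)s/\tau$ of $\hat u$ has modulus at least $1/5$, and its direction varies by at most one radian.
So the projection of $\hat u$ to some line moves monotonically with speed bounded below.
It follows that on each interval $\sum|\hat u(i)|^{-2}\le C$, and that $\arg\hat u$ changes by at most $2\pi$.
Thus the second sum in \eqref{e:sum} is $O(1+k|s|)$.
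By the induction hypothesis, the first sum differs by $O(1)$ from the increment of a continuous branch of $\log\hat u$ over $[0,k]$.
So it is $O(1+k|s|+\log|\hat u(k)|+\log|u_0|)$. Since $\log|u_0|\le M$, we get from \eqref{e:far} that
$$
\Bigl|\log\frac{w_k}{\hat w(k)}\Bigr|\le C|s|\bigl(M^2(1+k|s|)+M\log|\hat u(k)|\bigr)\le\frac{C|s|\,|\hat u(k)|}M .
$$
The right side tends to $0$, because $|s\hat u(k)|\le6$. Hence $|u_k-\hat u(k)|\le C|\hat u(k)|/M$, which proves \eqref{e:ind}.

In particular $|w_{k_1}|\ge2$. Whenever $|v|\ge2$ we have $|u|\ge1/|\tau|$, and \eqref{e:v} gives
$$
|v'|\ge e^{\Re s}\bigl(|v|-2M|\tau|^2\bigr)\ge e^{\Re s/2}|v| .
$$
So $w_k\to\infty$, and Step 1 is complete.

\smallskip
\emph{Step 2: the point $c$ is not principal.}
By Step 1, all forward images of $D$ lie in $\Delta_c$, where $P$ is injective. So $\kappa$ is injective on each of them.
By \eqref{e:u}, applying $P^q$ to $z$ changes $u$ by $O(q|v_0|)$ and multiplies $x$ by $1+o(1/q)$.
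So $P^q(z)$ lies in $D$, at hyperbolic distance $O(q/M)$ from $z$.
By Koebe's theorem, $\kappa(D)$ contains the disk around $\kappa(z)$ of radius
$2|\kappa(P^q(z))-\kappa(z)|=2|\tau\kappa(z)|$.

Put $D'=P^{q-m}(D)\subset\Delta_c$. Then $P^q(c)\in D'$, and $\kappa(D')$ contains a round disk $D^*$ that is centered at
$\kappa(P^q(c))=e^{-s}\kappa(c)$ and contains $\kappa(c)$.
Suppose that $c$ is principal. Then $\Psi$ and $(\kappa|_{D'})^{-1}$ both take the center of $D^*$ to $P^q(c)$.
So they agree on the intersection of their domains in $D^*$, which is convex.
By continuity, $c=\Psi(\kappa(c))\in D'$. This contradicts $c\notin\Delta_c$.
\end{proof}

\subsection{Construction of the loop}
\label{ss:loop}
Let $c_0$ and $W$ be as in Theorem \ref{t:handle}, and put $r=|\zeta(c_0)|$.
We take $\rho$ close to $1$, in particular with $\rho^{40}>r$, and set
$$
H=r^{-q}\ge M^{40},\qquad j=\lceil3M^{12}\rceil,\qquad N=(2j+1)\pi\le M^{13}.
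$$
Define a path of pairs $(s,v_0)$, and hence of pairs $(s,X)$, consisting of five legs.
\begin{enumerate}
\item[(L1)] $s=\frac aH\left(i+\frac aN\right)$ and $v_0=e^{-a}$, for $0<a\le1$.
\item[(L2)] $s=\frac1H\left(i+\frac1N\right)$ and $v_0=\exp\left(-1+\varphi\left(i+\frac1N\right)\right)$, for $0\le\varphi\le N$.
\item[(L3)] $v_0=-1$, while $s$ turns clockwise about $0$ until it reaches a positive number $s_1$.
\item[(L4)] $s=s_1$, while $v_0$ moves along the segment from $-1$ to $1+i\tau H$. Here $\tau H=1+o(1)$.
\item[(L5)] $X=iH$, while $s$ decreases from $s_1$ to $0$.
\end{enumerate}
As $a\to0$ in (L1), we have $X\to iH$. So adding the point $(s,X)=(0,iH)$ closes the path.
Along this closed path, $v_0$ winds $j$ times around $0$. We also have
\begin{equation}
\label{e:half}
\Re(1-v_0)\ge0,\qquad \frac H{CN}\le|X|\le3H .
\end{equation}
As $\Re\tau>0$, the number $X=-(1-v_0)/\tau$ is never positive.
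Thus $x_0=X^{-1/q}$ has a continuous branch on the closed path, and we choose it with argument $\arg\zeta(c_0)+O(1/q)$.
Its modulus lies between $r\rho$ and $r\rho^{-14}$.
We obtain a loop $\ell_0$ in the parameter space.

\begin{lem}
\label{l:legs}
All points of $\ell_0$ with $s\ne0$ are admissible.
So are all parameters with $0<s\le M^{-3}$ and $X=iH'$, where $6M^4\le H'\le H$.
\end{lem}

\begin{proof}
Only \eqref{e:adm} is not immediate from the formulas.

On (L1) and (L2), with $a=1$ on (L2), we have $|s|\le2a/H$ and
$$
v_0e^{ts}=\exp\Bigl(i\varphi'+a\,\frac{\varphi'-N}N\Bigr)\quad\text{for some }\varphi'\ge t|s|/2 .
$$
While this number has modulus at most $5$, its distance from $1$ is at least
$C^{-1}(\operatorname{dist}(\varphi',2\pi\Z)+a|\varphi'-N|/N)$.
Since $N$ is an odd multiple of $\pi$, it follows that
$$
|v_0e^{ts}-1|\ge\frac{a(1+|\varphi'-N|)}{CN}\ge\frac{a(1+\varphi')}{C'N^2}.
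$$
This implies \eqref{e:adm}, because $H/N^2\ge M^{14}$.

On (L3) we have $\Re s\ge|s|/(2N)$. So $|e^{ts}+1|$ is at least $1$ for $t|s|\le1$, and at least $t|s|/(2N)$ for all $t\ge0$.
This gives \eqref{e:adm}, because $|s|\le2/H$.

In the remaining cases $s$ is real, and $|v_0e^{ts}|\le5$ forces $ts$ to be bounded.
On (L4), the ray from $0$ through $v_0$ stays at distance at least $1/2$ from $1$.
If $X=iH'$, then $|v_0e^{ts}-1|\ge\Im v_0\ge sH'/2$, while $1+ts\le1+\log5<3$.
\end{proof}

Join $\ell_0$ to $T_n$ by keeping $X=iH$ and increasing $s$ from $s_1$ to $M^{-3}$.
By Lemmas \ref{l:adm} and \ref{l:legs}, this path and the part of $\ell_0$ with $s\ne0$ consist of hyperbolic maps.
By Lemma \ref{l:trap}, they lie in $\Hc_3$.
Continue inside $T_n$ to the point $(e^{-q^{-2}}\la,c_0)$, keeping $\zeta$ close to $\zeta(c_0)$, and then radially to $(\la,c_0)$.
Let $\ell$ be the loop that runs from $(\la,c_0)$ to $\ell_0$ along this path, goes around $\ell_0$, and returns the same way.

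The loop $\ell$ lies in $\ol{\Hc_3}$ and has property (1) of Theorem \ref{t:handle}.
It lies in $W$ if $\rho$ is close enough to $1$ and $n$ is large.
For small $\delta$, it meets $\{0<|s|\le\delta\}$ in exactly two arcs.
These are an initial arc of (L1), called the \emph{horocyclic end}, and a terminal arc of (L5), called the \emph{radial end}.

\section{Winding of external rays}
\label{s:rays}

\subsection{A locally constant index}
Consider the box
$$
\Pi=\{\,|s|\le\delta,\ \ 1/2\le|\zeta|\le\rho^5\,\}\subset V_B .
$$
We take $\delta<4^{-q}$, and so small that Corollary \ref{c:simple}(1) applies to all points of $\Pi$ with $s\ne0$.
Let $x_1$ be the $x$-coordinate of $P(z)$, so that $x_1/x_0$ is close to $\la$.
Join $z$ to $P(z)$ by the nearly circular arc
$$
\gamma=\{\chi(x_0(x_1/x_0)^t):0\le t\le1\},\qquad\text{where }\arg(x_1/x_0)\in(0,2\pi).
$$
On $\gamma$ we have $M^{9/2}\le|u|\le3^q$. By \eqref{e:u}, the map $P^q$ changes $u$ by $q(1+o(1))$ there. Hence
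\begin{equation}
\label{e:disp}
|P^q(y)-y|\ge\frac1{C|u(y)|}\qquad(y\in\gamma).
\end{equation}
Let $L(y)$ be the branch of $\log\frac{y-z}{y-P(z)}$ on the complement of $\gamma$ that vanishes at $\infty$.
The arc $\gamma$ splits into a bounded number of pieces whose direction varies by less than one radian. So $|\Im L|\le C$.

Suppose that $[P]\in\Pi\cap\Mc_3$ and $s\neq0$. Let $R$ be an external ray fixed by $P^q$.
It lands at a fixed point $\beta$ of $P^q$. Since $\beta$ is simple, it is repelling, and by \eqref{e:disp} it is not on $\gamma$.
Continue the logarithm from $\infty$ to $\beta$ along $R$, and call the resulting value $L_R$. Then
$$
L_R=L(\beta)+2\pi i\,j_R
$$
for an integer $j_R$. Up to sign, this is the intersection number of $R$ and $\gamma$.
A periodic ray landing at a repelling point moves continuously, together with its landing point, under small changes of the polynomial
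\cite{DH}, \cite[Appendix B]{GM}. Therefore
$$
I(P)=\max\{|j_R|:P^q(R)=R\}
$$
is a locally constant function on $(\Pi\cap\Mc_3)\setminus\{s=0\}$.

\begin{lem}
\label{l:upper}
If $|\zeta|=\rho^5$, then $I(P)\le M^{12}$.
\end{lem}

\begin{proof}
For $k\ge0$, let $R_k$ be the piece of $R$ on which the Green function lies between $e^{-k-1}$ and $e^{-k}$.
Apply Koebe's theorem to the inverse of the logarithmic B\"ottcher coordinate, on the disks of radii $e^{-k}/2$ centered at the midpoints of these pieces.
The disks have bounded overlap, and their images lie in a bounded set. So
$$
\sum_{k\ge0}\operatorname{length}(R_k)^2\le C .
$$
Also, the length of $R_k$ is at most $C$ times its distance from the filled Julia set.
The latter contains $z$ and $P(z)$, so the argument of $\frac{y-z}{y-P(z)}$ changes by at most $C$ along $R_k$.

Suppose that $y\in R\cap\gamma$. The first $2q$ iterates of $y$ stay in $\Delta_c$, so the Green function at $P^q(y)$ is less than $1$.
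Thus $y\in R_k$ and $P^q(y)\in R_{k'}$ for some $k$ and $k'\ge0$ with $k-2q\le k'\le k$.
Since $|\zeta|=\rho^5$, we have $|u|\le M^{11/2}$ on $\gamma$. By \eqref{e:disp} and the Cauchy--Schwarz inequality,
$$
\sum_{i=k'}^k\operatorname{length}(R_i)^2\ge\frac1{CqM^{11}} .
$$
Each piece occurs in at most $2q+1$ such sums. So at most $Cq^2M^{11}$ pieces meet $\gamma$.

Along a piece that misses $\gamma$, the continued logarithm and $L$ have the same increment.
Along a maximal run of $l$ consecutive pieces that meet $\gamma$, their increments differ by at most $Cl+2\sup|\Im L|$.
Hence $|j_R|\le Cq^2M^{11}\le M^{12}$.
\end{proof}

\subsection{The two ends of the loop}

\begin{lem}
\label{l:ends}
We have $I\le M^{12}$ on the radial end and $I>M^{12}$ on the horocyclic end.
\end{lem}

\begin{proof}
Start at a point of the radial end. Keep $s$ fixed, put $X=iH'$, and decrease $H'$ from $H$ until $|\zeta|=\rho^5$.
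Along the way $H'\ge M^{9/2}$, so the path stays in $\Pi\cap\Mc_3$ by Lemmas \ref{l:adm} and \ref{l:legs}.
The first claim now follows from Lemma \ref{l:upper}.

For the second claim we follow one ray along the whole of $\ell_0$. Let $s\ne0$.
By \eqref{e:half}, the principal root
$$
x=x_0\Bigl(\frac{1-v_0}{1-v}\Bigr)^{1/q}
$$
defines a local inverse of the function $v$ on the disk $|v|\le1/4$.
On the smaller disk $|v|\le1/8$, formula \eqref{e:u} shows that $P^q$ multiplies $x$ by $1+O(|s|)$, so it preserves this branch.
By \eqref{e:v}, it has the form $v\mapsto e^{qs}v+O(qM|s|^2)$.
By Rouch\'e's theorem, it has a unique fixed point $\beta$ there, with $|v(\beta)|<1/8$, and $\beta$ moves continuously.
Its $x$-coordinate is $x_0\xi^{1/q}$, where
$$
\xi=\frac{1-v_0}{1-v(\beta)},\qquad|\arg\xi|\le\frac{2\pi}3 .
$$
At both ends of the loop, $\xi\to0$ and $\beta\to0$. We set $\xi=\beta=0$ at the parabolic parameter.

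For $s\neq0$ the map lies in $\Hc_3$, so its Julia set is a Jordan curve.
Hence $\beta$ is the landing point of a unique external ray $R$. This ray is fixed by $P^q$ and moves continuously.
The points $z$ and $P(z)$ lie in the basin of $0$. So $L_R$ is defined on all of $\ell_0\setminus\{s=0\}$,
where it is a continuous logarithm of
$$
w=\frac{\beta-z}{\beta-P(z)} .
$$
The number $L(\beta)$ has the same limit at both ends.
Therefore the values of $j_R$ on the two ends differ by the winding number of $w$ around $0$ along $\ell_0$.

We compute this winding number by discarding factors that do not wind.
The difference quotient of $\chi$ has no zeros on the polydisk of parameters and pairs of points.
So $w$ can be replaced with
$$
\frac{\xi^{1/q}-1}{\xi^{1/q}-x_1/x_0}.
$$
The denominator does not wind, since $\xi^{1/q}$ stays in a narrow sector around the positive axis while $x_1/x_0$ stays near $\la$.
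The function $(\xi^{1/q}-1)/(\xi-1)$ is continuous and has no zeros on the closed sector $|\arg\xi|\le2\pi/3$.
So the numerator winds as many times as
$$
1-\xi=v_0\cdot\frac{1-v(\beta)/v_0}{1-v(\beta)} .
$$
The last factor has positive real part, because $|v_0|\ge1/3$, and it tends to $1$ at both ends.
Thus $w$ winds as many times as $v_0$, namely $j$ times.
On the horocyclic end we get $|j_R|\ge j-M^{12}>M^{12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:handle}]
The loop $\ell$ was constructed in Section \ref{ss:loop}. For $[P]\in\Mc_3$, put
$$
\Theta([P])=
\begin{cases}
|s|/\delta \bmod 1&\text{if $[P]\in\Pi$, $s\ne0$ and $I(P)>M^{12}$,}\\
0&\text{otherwise.}
\end{cases}
$$
This function is continuous at points of $\Pi$ with $s=0$ or $|s|=\delta$, because $|s|/\delta$ is an integer there.
Elsewhere on $\Pi\cap\Mc_3$, the index $I$ is locally constant.
So $\Theta$ is continuous in the interior of $\Pi$ and, by Lemma \ref{l:upper}, vanishes near the remaining points with $|\zeta|=\rho^5$.
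It can be discontinuous only at points of $\Pi$ with $|\zeta|=1/2$.
By Lemma \ref{l:ends}, it goes once around $\R/\Z$ along the horocyclic end and vanishes on the rest of $\ell$.
\end{proof}

Lemma \ref{l:ends} also shows that the two ends lie in different components of $\Hc_3\cap\Pi$.
Thus $\Hc_3$ bumps into itself at the parabolic point of $\ell$.

\section{Infinite products of loops}
\label{s:main}

\begin{proof}[Proof of the Main Theorem]
We may assume that $W$ is open. By Theorem \ref{t:yz}, it contains a point $P_*=[P_{\la,c_*}]$ at which two distinct central capture components $B$ and $B'$ touch.
By Lemma \ref{l:chart}, the sets $V_B$ and $V_{B'}$ are open and disjoint. So $P_*$ belongs to neither of them.
For a small $\eps>0$, the conditions $|\mu-\la|\le\eps$, $|\zeta|=1/2$ define compact sets $E\subset V_B$ and $E'\subset V_{B'}$.

\smallskip
\emph{The loops.}
Since $B$ and $B'$ are Jordan domains, each of them contains an arc that lands at $c_*$ and lies in $W$.
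Choose points $c_k\to c_*$ on these arcs with $|\zeta(c_k)|>9/10$, taking $c_k\in B$ for odd $k$ and $c_k\in B'$ for even $k$.
Theorem \ref{t:handle} provides loops $\ell_k$ in $W\cap\ol{\Hc_3}$, based at $(\la,c_k)$, whose diameters tend to $0$.
We can arrange that their indices $n_k$ increase and that $|\om_{n_k}-\la|<\eps/2$.
Let $\tilde\ell_k$ be the loop that goes from $P_*$ to $(\la,c_k)$ along the chosen arc, runs around $\ell_k$, and returns.

The multipliers along all $\tilde\ell_l$ with $l\ne k$ form a compact set that does not contain $\om_{n_k}$.
So we can choose the box $\Pi_k$ for $\ell_k$ so thin that it misses all these loops.
Let $\Theta_k$ be the corresponding function. Its discontinuities lie in $E$ for odd $k$ and in $E'$ for even $k$.

For an infinite set $S=\{i_1<i_2<\cdots\}$ of positive integers, form the concatenation
$$
\ell_S=\tilde\ell_{2i_1-1}\,\tilde\ell_{2i_1}\,\tilde\ell_{2i_2-1}\,\tilde\ell_{2i_2}\cdots .
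$$
The factors shrink to $P_*$, so this is a loop in $W\cap\ol{\Hc_3}$.
There is a family of continuum many infinite sets $S$ with finite pairwise intersections.
We show that the corresponding classes are linearly independent in $H_1(\Mc_3)$.

Suppose that $\sum_{l=1}^t a_l[\ell_{S_l}]=0$ for distinct members $S_l$ of this family, with $a_1>0$.
Then there are a compact oriented surface $\Sigma$ with one boundary circle and a continuous map $F:\Sigma\to\Mc_3$
that traces $\ell_{S_1}^{a_1}\cdots\ell_{S_t}^{a_t}$ on $\partial\Sigma$.
Call $k$ \emph{free} if $\ell_k$ occurs in $\ell_{S_1}$ but in no other $\ell_{S_l}$.
There are infinitely many free indices of each parity.
For free $k$, let $J_k\subset\partial\Sigma$ be the arc on which $F$ traces $\ell_k$ within the first copy of $\ell_{S_1}$.
These arcs follow each other in the order of their indices.

\smallskip
\emph{Every free loop is connected to $E$ or $E'$.}
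Let $k$ be free and odd, and let $G$ be the component of the open set $F^{-1}(V_B)$ that contains $J_k$.
We claim that $G$ meets $F^{-1}(E)$.
If it does not, define a map $\Sigma\to\R/\Z$ as $\Theta_k\circ F$ on $G$ and as $0$ elsewhere.
This map is continuous on the open set $G$ and vanishes outside its compact subset $G\cap F^{-1}(\Pi_k)$.
So it is continuous on $\Sigma$.
On $\partial\Sigma$ it vanishes except on the arcs that trace $\ell_k$ and lie in $G$.
There is at least one such arc, and each contributes $+1$ to the degree.
But a continuous map $\Sigma\to\R/\Z$ has degree zero on $\partial\Sigma$. This proves the claim.
The same argument applies to even $k$, with $V_{B'}$ and $E'$.

\smallskip
\emph{The contradiction.}
Only finitely many components of $F^{-1}(V_B)$ meet the compact set $F^{-1}(E)$.
So one of them, $G$, contains infinitely many arcs $J_k$ with odd $k$.
Likewise, one component $G'$ of $F^{-1}(V_{B'})$ contains infinitely many arcs $J_k$ with even $k$.
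The sets $G$ and $G'$ are disjoint, open and connected.

Choose points $y_1,y_1',y_2,y_2',\dots$ in this order on $\partial\Sigma$, with $y_i\in G$ and $y_i'\in G'$.
Attach a disk to $\partial\Sigma$ to get a closed surface.
Let $\sigma_i$ be a closed curve made of a path in $G$ from $y_{2i-1}$ to $y_{2i}$ and the chord joining these points in the disk.
Define $\sigma_i'$ in the same way from $G'$, $y'_{2i-1}$ and $y'_{2i}$.
Then $\sigma_i$ and $\sigma'_l$ cross exactly once if $i=l$, and are disjoint otherwise.
So the classes of all the $\sigma_i$ are linearly independent in the homology of the closed surface with coefficients in $\Z/2$.
This is impossible, since that group is finite.
\end{proof}

\end{document}
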